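\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{df}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\def\TT{\mathbb T}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\NN{\mathcal N}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\saw}{saw}

\begin{document}

\title{Anderson localisation for quasiperiodic operators\\ with generic finitely smooth hulls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
One-dimensional quasiperiodic Schr\"odinger operators with any number of frequencies are studied for hull functions in the H\"older space $C^\kappa$, where $\kappa>0$ is an arbitrary non-integer. For an open dense set of hulls, every coupling and almost every frequency, we prove that the Lyapunov exponent is continuous and that Anderson localisation holds wherever it is positive. At strong coupling it is positive at all energies for most frequencies. We also give explicit hulls of any finite smoothness for which these conclusions hold at every Diophantine frequency. The main ingredient is a lower bound on the distance between the spectra of disjoint intervals, valid at all couplings, which is derived from the roughness of the hull.
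\end{abstract}

\section{Introduction}

Let $\TT^\nu=(\RR/\ZZ)^\nu$, where $\nu\ge1$ is arbitrary. A continuous hull function $v:\TT^\nu\to\RR$, a frequency $\alpha\in\TT^\nu$, a phase $\omega\in\TT^\nu$ and a coupling $g>0$ determine the operator $H=H(\omega,\alpha;g)$ acting on $\ell_2(\ZZ)$ by
\begin{equation}\label{eq:H}
(H\psi)(x)=\psi(x+1)+\psi(x-1)+g\,v(\omega+\alpha x)\,\psi(x)~.
\end{equation}
The frequency is called Diophantine if, for some $c>0$ and some integer $A\geq 1$,
\begin{equation}\label{eq:dioph}
\dist(\langle m,\alpha\rangle,\ZZ)\ge c\,\|m\|^{-A}~,\qquad m\in\ZZ^\nu\setminus\{0\}~.
\end{equation}
Almost every $\alpha$ is Diophantine. We write $\NN$ for the density of states measure and $\gamma\ge0$ for the Lyapunov exponent. They are related by the Thouless formula (see \cite{DF}),
\begin{equation}\label{eq:thouless}
\gamma(E)=\int\log|E-E'|\,d\NN(E')~.
\end{equation}

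For analytic non-constant $v$ there is a non-perturbative theory, which began with the work \cite{J} on the almost Mathieu operator. It has three main statements. Positivity of $\gamma$ implies Anderson localisation for almost every frequency \cite{BG,Bou05}. Both $\gamma$ and the integrated density of states are weakly H\"older continuous \cite{GS01}. At strong coupling, $\gamma$ is positive at all energies \cite{SS,BG}. Parts of this theory were extended to Gevrey classes in \cite{Kl1,Kl2}. Strong-coupling localisation for analytic hulls on $\ZZ^d$ was proved for most frequencies in \cite{Bou07,JLS}, and recently, for $\nu=1$, at every Diophantine frequency \cite{CSZ}.

For hulls with finitely many derivatives the known results are more special. Hulls of cosine shape with $\nu=1$ were treated at strong coupling in \cite{Sin,FSW,WZ,FV}. Monotone and nearly monotone hulls, which are discontinuous, were treated non-perturbatively in \cite{JK,JLSt}. The preprint \cite{CGS} deals with general H\"older hulls, but it discards a set of energies, and so does not give pure point spectrum. H\"older hulls with point spectrum at weak coupling were constructed in \cite{DG}. There are also negative results. For a fixed frequency, a generic continuous hull produces no eigenvalues for almost every phase \cite{BD}, and positivity of the Lyapunov exponent is not an open property in the smooth topology \cite{WY}.

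Chulaevsky and Sodin \cite{CS} asked whether localisation survives when $v$ has only finitely many derivatives, and pointed out the lack of answers for explicit $v$. Developing \cite{Chan,Chu}, they proved localisation at strong coupling, in any dimension, when $v$ is a sample of a stationary Gaussian process, with probability tending to one as $g\to\infty$. Here we work in dimension one and with a fixed, non-random hull. We show that all three statements of the analytic theory hold for an open dense set of hulls in every non-integer H\"older class, and also for some explicit hulls.

Throughout, $\kappa>0$ is not an integer, $k=\lfloor\kappa\rfloor$ and $r=k+2$. The Banach space $C^\kappa(\TT^\nu)$ consists of the real functions whose derivatives of order $k$ are $(\kappa-k)$-H\"older; its norm is denoted $\|\cdot\|_\kappa$. The properties that we establish are the following.
\begin{itemize}
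\item[\bf (C)] For all $E\in\RR$ and $0<\delta<1$,
\[\NN([E,E+\delta])+|\gamma(E+\delta)-\gamma(E)|\le C\exp(-|\log\delta|^{1/20})~.\]
\item[\bf (L)] For almost every $\omega$, the spectrum of $H$ in $\{\gamma>0\}$ is pure point, and every eigenfunction $\psi$ with eigenvalue $E$ in this set satisfies
\[\lim_{|x|\to\infty}\frac{1}{2|x|}\log\big(|\psi(x)|^2+|\psi(x+1)|^2\big)=-\gamma(E)~.\]
\item[\bf (D)] For every compact $J\subset\{\gamma>0\}$ there are $C,c>0$ such that
\[\int_{\TT^\nu}\sup_{t\in\RR}\big|\langle e^{-itH}\mathbf 1_J(H)\delta_0,\delta_x\rangle\big|\,d\omega\le C\exp\big(-c\log^2(|x|+1)\big)~,\qquad x\in\ZZ~.\]
\end{itemize}

\begin{thm}\label{t:generic}
There is an open dense set $\mathcal U\subset C^\kappa(\TT^\nu)$ such that the following holds for every $v\in\mathcal U$ and every $g>0$. Properties {\rm (C)}, {\rm (L)} and {\rm (D)} hold for almost every $\alpha\in\TT^\nu$, and
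\begin{equation}\label{eq:pos}
\mes\Big\{\alpha:\ \inf_{E\in\RR}\gamma(E)<\log g-s\Big\}\le C_v\exp(-s^{1/10})~,\qquad s>0~,
\end{equation}
where $C_v$ does not depend on $g$.
\end{thm}

To describe the explicit hulls, let $b(t)=\mathsf B_{r+1}(\{t\})/(r+1)!$, where $\mathsf B_{r+1}$ is the Bernoulli polynomial and $\{t\}$ is the fractional part. Thus $b$ is a $1$-periodic function of class $C^{r-1}$, and $b^{(r)}(t)=\saw(t):=\{t\}-\frac12$ off the integers. Put
\begin{equation}\label{eq:w}
w(\omega)=\sum_{j\ge1}2^{-\kappa j^3}\,b\Big(2^{j^3}\big(\omega_1+2^{-5j}\cos2\pi\omega_1\big)\Big)\ \in C^\kappa(\TT^\nu)~.
\end{equation}

\begin{thm}\label{t:explicit}
Let $v=v_0+\tau w$, where $\tau\ne0$ and $v_0$ is an arbitrary function in $C^{\kappa'}(\TT^\nu)$, $\kappa'>\kappa$. Then {\rm (C)}, {\rm (L)} and {\rm (D)} hold for every Diophantine $\alpha$ and every $g>0$, and $\gamma(E)\ge\log g-C_{v,\alpha}$ for all $E$.
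\end{thm}

\begin{rmk}
At strong coupling the whole spectrum is therefore pure point. In Theorem~\ref{t:generic} this holds outside a set of frequencies whose measure tends to zero as $g\to\infty$. In Theorem~\ref{t:explicit} it holds for every Diophantine $\alpha$ and all $g\ge g_0(v,\alpha)$; one may take, for example, $v_0=\sum_i\cos2\pi\omega_i$, with $\kappa$ as large and $\tau$ as small as one wishes. No transversality or Morse condition is imposed on $v_0$.
\end{rmk}

\begin{rmk}
We do not settle the question of \cite{CS} in full. First, the proof is one-dimensional, and $\ZZ^d$ with $d\ge2$ is not covered. Second, $\mathcal U$ is open and dense in the norm topology of $C^\kappa$, in which smooth functions are not dense. Its elements belong to no class $C^{\kappa'}$ with $\kappa'>\kappa$, so nothing is claimed about a general $C^\infty$ hull.
\end{rmk}

The theorems follow from three propositions. Proposition~\ref{p:crit} deduces (C), (L) and (D) from a separation estimate for finite-volume spectra. Proposition~\ref{p:sep}, the main step, proves this estimate for a class of hulls which we call irregular. Proposition~\ref{p:ex} shows that the hulls in the two theorems are irregular.

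\paragraph{A criterion for localisation}
For an interval $I\subset\ZZ$, let $H_I$ be the restriction of $H$ to $I$. Denote by $\mathcal R_n$ the set of $(\omega,\alpha)$ for which there are disjoint intervals $I,\tilde I\subset[1,2^n]$ with
\[\dist\big(\sigma(H_I),\sigma(H_{\tilde I})\big)\le g\,2^{-n^{19}}~,\]
and let $\mathcal R_n(\alpha)=\{\omega:(\omega,\alpha)\in\mathcal R_n\}$.

\begin{prop}\label{p:crit}
Let $v\in C^\kappa(\TT^\nu)$, let $\alpha$ be Diophantine, and let $g>0$. Assume that, for some $n_1\ge2$,
\begin{equation}\label{eq:sep}
\text{\bf (SEP)}_{n_1}\qquad \mes\mathcal R_n(\alpha)\le2^{-n^2/2}~,\qquad n\ge n_1~.
\end{equation}
Then {\rm (C)}, {\rm (L)} and {\rm (D)} hold, and $\gamma\ge\log g-Cn_1^{19}$ with an absolute constant $C$.
\end{prop}

\paragraph{Irregular hulls}
Let $\Omega$ be either $\TT^\nu\times\TT^\nu$ (the frequency varies) or $\TT^\nu\times\{\alpha\}$ (the frequency is fixed), with the Lebesgue probability measure $\PP$. A \emph{cube} is a dyadic cube in $\Omega$, of dimension $2\nu$ or $\nu$ respectively. The normalised measure and the average on a cube $Q$ are denoted $\PP_Q$ and $\EE_Q$. Let $e_1$ be the unit vector in the direction of $\omega_1$, and let $\Delta_hu=u(\cdot+he_1)-u$. For $\mu\in\RR^N$ put
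\[D_h[v,\mu](\omega,\alpha)=\sum_{y=1}^N\mu_y\,(\Delta_h^rv)(\omega+\alpha y)~.\]
We use the scales $\ell_j=2^{-j^3}$.

\begin{df}\label{d:irr}
A hull $v\in C^\kappa(\TT^\nu)$ is \emph{irregular on $\Omega$} if there are integers $B,n_0\ge1$ with the following property. For every $j\ge n_0$ there are a step $0<h\le\ell_j$ and a set $\mathcal E_j$ with $\PP(\mathcal E_j)\le2^{-j}$, which is a union of cubes of side $2^{Bj}\ell_j$, such that every other cube $Q$ of this side satisfies
\begin{equation}\label{eq:irr}
\PP_Q\big\{|D_h[v,\mu]|\ge2^{-Bj}\ell_j^\kappa\,\|\mu\|_1\big\}\ge n^{-2}~,\qquad n_0\le n\le j~,\quad\mu\in\RR^{2^n}~.
\end{equation}
\end{df}

This says that the roughness of $v$ does not cancel in linear combinations of translates along an orbit. It is a deterministic substitute for the local non-determinism of the Gaussian processes in \cite{CS}.

\begin{prop}\label{p:sep}
If $v$ is irregular on $\Omega$, there is $n_*$, independent of $g$, such that $\PP(\mathcal R_n\cap\Omega)\le2^{-n^2}$ for all $n\ge n_*$ and all $g>0$.
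\end{prop}

\begin{prop}\label{p:ex}
{\rm (a)} The hulls which are irregular on $\TT^\nu\times\TT^\nu$ include an open dense set $\mathcal U\subset C^\kappa(\TT^\nu)$.
{\rm (b)} The hulls of Theorem~\ref{t:explicit} are irregular on $\TT^\nu\times\{\alpha\}$ for every Diophantine $\alpha$.
\end{prop}

\begin{rmk}
The idea behind Proposition~\ref{p:sep} is as follows. On a small cube, an isolated eigenvalue is the sum of an algebraic function and a linear combination of translates of $v$, up to a negligible error. By irregularity, the difference of two such eigenvalues cannot be very small on almost all of the cube. Repeating this on many scales shows that it is very small only on a set of tiny measure. The isolation comes from interlacing and an induction in which the intervals are cut in half. Neither positivity of $\gamma$ nor decay of eigenfunctions is used.

Several of the tools are borrowed. Two-interval estimates uniform in the energy are standard in multi-scale analysis \cite{vDK}, and for analytic hulls they were obtained from resultants in \cite{GS11}. Interlacing is used in different ways in \cite{JK,FV}. The derivative bounds in Lemma~\ref{l:alg} follow the method of Yomdin \cite{Y}. The control of determinants through equidistribution in Section~\ref{S:crit} is close to \cite{CGS}.
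\end{rmk}

\paragraph{Proof of Theorems~\ref{t:generic} and~\ref{t:explicit}.}
Theorem~\ref{t:explicit} is the combination of Propositions~\ref{p:ex}(b), \ref{p:sep} and~\ref{p:crit}. Now let $v\in\mathcal U$. By Proposition~\ref{p:sep} and Markov's inequality, for $n\ge n_*$ the set of $\alpha$ with $\mes\mathcal R_n(\alpha)>2^{-n^2/2}$ has measure at most $2^{-n^2/2}$. Hence, for $n_1\ge n_*$, condition $\text{(SEP)}_{n_1}$ fails on a set of frequencies of measure at most $C2^{-n_1^2/2}$. Almost every $\alpha$ thus satisfies it with some $n_1$, and Proposition~\ref{p:crit} gives (C), (L) and (D). Taking $n_1$ of order $s^{1/19}$ gives (\ref{eq:pos}).\qed

\section{Spectral consequences: Proof of Proposition~\ref{p:crit}}\label{S:crit}

In this section $v$, $\alpha$ and $g$ are fixed. Constants may depend on them and on $n_1$, unless they are said to be absolute.

\subsection{Density of states}

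Let $n\ge n_1$, $N=2^n$ and $L=2^{\lceil n/2\rceil}$, and let $J$ be an open interval of length at most $g2^{-n^{19}}$. Split $[1,N]$ into $N/L$ blocks of length $L$. If $\omega\notin\mathcal R_n(\alpha)$, at most one block has spectrum in $J$. Integrating over $\omega$ the total number of eigenvalues of the blocks in $J$, we get
\[\frac NL\int\#\big(\sigma(H_{[1,L]})\cap J\big)\,d\omega\le L+N2^{-n^2/2}~.\]
Each cut between two blocks is a perturbation of rank two. Therefore
\begin{equation}\label{eq:dos}
\NN(J)\le\frac1L\int\#\big(\sigma(H_{[1,L]})\cap J\big)\,d\omega+\frac4L\le C2^{-n/2}~.
\end{equation}
It follows that $\NN\{E':|E'-E|<ge^{-t}\}\le C\exp(-ct^{1/19})$ for $t\ge n_1^{19}$, with absolute $C$ and $c$. By (\ref{eq:thouless}),
\[\gamma(E)\ge\log g-\int_0^\infty\NN\{E':|E'-E|<ge^{-t}\}\,dt\ge\log g-Cn_1^{19}~,\]
again with an absolute constant.

For $0<\eta<1$ let $\gamma_\eta(E)=\int\log\max(|E-E'|,\eta)\,d\NN(E')$. The same bound gives
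\begin{equation}\label{eq:trunc}
\NN([E-2\eta,E+2\eta])+|\gamma_\eta(E)-\gamma(E)|\le C\exp(-c|\log\eta|^{1/19})~.
\end{equation}
Since $\gamma_\eta$ is $\eta^{-1}$-Lipschitz, the choice $\eta=\sqrt\delta$ proves (C).

\subsection{Determinants and the Green function}

\begin{lemma}\label{l:equi}
There is $\beta\in(0,1)$ such that, for every $\omega$, every interval $I$ with $L$ points and every $1$-Lipschitz function $\Phi:\RR\to\RR$,
\[\Big|\tr\Phi(H_I)-L\int\Phi\,d\NN\Big|\le CL^{1-\beta}~.\]
\end{lemma}

\begin{proof}
We may assume that $I=[1,L]$ and $\Phi(0)=0$. For $l\le L$ let $\Psi(\omega)=l^{-1}\tr\Phi(H_{[1,l]}(\omega))$. By Weyl's inequality, $\Psi$ is bounded and H\"older continuous, uniformly in $l$ and $\Phi$. Cut $I$ into blocks of length $l$ and two shorter end pieces. By Lidskii's inequality, each cut changes $\tr\Phi$ by at most its trace norm, which is $2$. Averaging over the $l$ possible positions of the cuts, we find
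\[\tr\Phi(H_I)=\sum_{x=0}^{L-1}\Psi(\omega+\alpha x)+O(L/l+l)~.\]
Replace $\Psi$ by its Fej\'er mean of order $m$ and use (\ref{eq:dioph}). This shows that the sum equals $L\int\Psi\,d\omega+O(Lm^{-c}+m^{\nu+A})$. Letting $L\to\infty$ with $l$ fixed gives $\int\Psi\,d\omega=\int\Phi\,d\NN+O(1/l)$. It remains to take $l$ and $m$ to be small powers of $L$.
\end{proof}

An interval $I$ with $L$ points is called \emph{$E$-resonant} if $\dist(E,\sigma(H_I))<\exp(-\log^{20}L)$.

\begin{lemma}\label{l:green}
As $L\to\infty$, uniformly in $\omega$ and $E$:
\begin{enumerate}
\item[(a)] $\log|\det(H_I-E)|\le\gamma(E)\,\#I+o(L)$ for every interval $I$ with $\#I\le L$;
\item[(b)] if $\#I=L$ and $I$ is not $E$-resonant, then
\[|(H_I-E)^{-1}(x,y)|\le\exp\big(-\gamma(E)|x-y|+o(L)\big)~,\qquad x,y\in I~.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta=L^{-\beta/2}$ and $\Phi(t)=\log\max(|t-E|,\eta)$. By Lemma~\ref{l:equi} and (\ref{eq:trunc}), $\tr\Phi(H_I)=\gamma(E)\,\#I+o(L)$. This implies (a).

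Apply Lemma~\ref{l:equi} to the piecewise linear function equal to $1$ on $[E-\eta,E+\eta]$ and to $0$ outside $[E-2\eta,E+2\eta]$. Together with (\ref{eq:trunc}), it shows that $H_I$ has at most $CL\exp(-c\log^{1/19}L)$ eigenvalues within $\eta$ of $E$. In the setting of (b), each such eigenvalue $\lambda$ satisfies $\log|\lambda-E|\ge\Phi(\lambda)-\log^{20}L$. Hence
\[\log|\det(H_I-E)|\ge\gamma(E)L-o(L)~.\]
By Cramer's rule, for $x\le y$ the modulus of the Green function is
\[\frac{|\det(H_{I\cap(-\infty,x)}-E)|\;|\det(H_{I\cap(y,\infty)}-E)|}{|\det(H_I-E)|}~,\]
and (b) follows from (a).
\end{proof}

\subsection{Localisation}

Fix $0<\theta\le1/4$. For large $|x|$ consider the disjoint intervals
\[I_0=\{y:|y|\le\theta|x|\}~,\qquad I_x=\{y:|y-x|\le(1-2\theta)|x|\}~.\]
Both lie in $(-2^{n-1},2^{n-1}]$, where $n$ is the least integer with $2^n>4|x|$. Let $\mathcal R_n'=\mathcal R_n(\alpha)+2^{n-1}\alpha$. For large $|x|$ we have $2\exp(-\log^{20}(\theta|x|))\le g2^{-n^{19}}$. Therefore
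\begin{equation}\label{eq:either}
\text{if $\omega\notin\mathcal R_n'$, there is no $E$ for which both $I_0$ and $I_x$ are $E$-resonant.}
\end{equation}
By (\ref{eq:sep}) and the Borel--Cantelli lemma, almost every $\omega$ lies in only finitely many of the sets $\mathcal R_n'$. Fix such an $\omega$.

Let $\psi\not\equiv0$ be a polynomially bounded solution of $H\psi=E\psi$ with $\gamma(E)>0$. We use the Poisson formula, which expresses $\psi$ in an interval through the Green function and the values of $\psi$ at the two adjacent points. If $I_0$ were non-resonant for arbitrarily large $|x|$, Lemma~\ref{l:green}(b) would give $\psi(0)=\psi(1)=0$. So $I_0$ is $E$-resonant for all large $|x|$. By (\ref{eq:either}), $I_x$ is not, and hence
\[|\psi(x)|\le\exp\big(-(1-2\theta)\gamma(E)|x|+o(|x|)\big)~.\]
Since $\theta$ is arbitrary, $\psi$ decays at rate at least $\gamma(E)$. It cannot decay faster, because the transfer matrices are unimodular and their entries are determinants bounded by Lemma~\ref{l:green}(a). By Schnol's lemma (see \cite{DF}), the spectral measures are carried by the energies that admit a polynomially bounded solution. This proves (L).

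To prove (D), take $\theta=1/4$, and note that $\min_J\gamma>0$ by (C). Let $\partial$ be the set of the four points adjacent to $I_0$ and $I_x$. Let $(\psi_i)$ be an orthonormal basis of eigenfunctions for the range of $\mathbf 1_J(H)$. If $\omega\notin\mathcal R_n'$, then (\ref{eq:either}) and Lemma~\ref{l:green}(b) give
\[\min(|\psi_i(0)|,|\psi_i(x)|)\le e^{-c|x|}\sum_{y\in\partial}|\psi_i(y)|~.\]
By Cauchy--Schwarz, $\sum_i|\psi_i(0)\psi_i(x)|\le8e^{-c|x|}$. For $\omega\in\mathcal R_n'$ this sum is at most $1$. The integral in (D) is thus at most $8e^{-c|x|}+2^{-n^2/2}$.\qed

\section{Separation of spectra: Proof of Proposition~\ref{p:sep}}\label{S:sep}

In this section $N=2^n$ and $n$ is sufficiently large. Constants depend on $\nu$, $\kappa$, $\|v\|_\kappa$, $B$ and $n_0$, but not on $g$. Points of $\Omega$ are denoted $z=(\omega,\alpha)$. The Jacobi matrix $K_I=g^{-1}H_I$ has diagonal entries $V_y(z)=v(\omega+\alpha y)$ and non-zero off-diagonal entries. Its spectrum is simple, and this remains true for any real diagonal.

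Until Section~\ref{s:bis} we fix two disjoint non-empty intervals $I,\tilde I\subset[1,N]$ and two indices $a,\tilde a$. Let $\lambda$ be the $a$-th eigenvalue of $K_I$, and let $\tilde\lambda$ be the $\tilde a$-th eigenvalue of $K_{\tilde I}$, in increasing order. Let $\psi,\tilde\psi$ be the real normalised eigenvectors, extended by zero. Put
\[f=\lambda-\tilde\lambda~,\qquad\mu_y=\psi(y)^2-\tilde\psi(y)^2~,\]
\[\Gamma=\min\Big\{\dist\big(\lambda,\sigma(K_I)\setminus\{\lambda\}\big),\ \dist\big(\tilde\lambda,\sigma(K_{\tilde I})\setminus\{\tilde\lambda\}\big)\Big\}~,\]
where the distance to the empty set is infinite. Note that $\|\mu\|_1=2$.

\subsection{The polynomial model}

Given a cube of side $\Lambda$, write $V_y=p_y+u_y$, where $p_y$ is the Taylor polynomial of degree $k$ of $V_y$ at the centre of the cube. For $0\le i\le r$,
\begin{equation}\label{eq:taylor}
|\Delta_h^iu_y|\le C(N\Lambda)^\kappa\,(h/\Lambda)^{\min(i,\kappa)}~,
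\end{equation}
provided that all the points involved lie in the cube. Indeed, for $i\le k$ we have $|\partial_{\omega_1}^iu_y|\le C(N\Lambda)^{\kappa-i}$, while for $i>k$ we have $\Delta_h^iu_y=\Delta_h^iV_y=O(h^\kappa)$.

We denote by $f^0$, $\mu^0$, $\Gamma^0$ the quantities above for the matrices with diagonal $p_y$. They are defined on the whole Euclidean space containing the cube. If $\max_y|u_y|\le\varepsilon$, then $|f-f^0|\le2\varepsilon$ and $\Gamma^0-2\varepsilon\le\Gamma\le\Gamma^0+2\varepsilon$. If also $\varepsilon\le\Gamma^0/4$, perturbation theory for an isolated eigenvalue gives
\begin{equation}\label{eq:pert}
\Big|f-f^0-\sum_y\mu^0_yu_y\Big|\le C\varepsilon^2/\Gamma^0~.
\end{equation}

\begin{lemma}\label{l:alg}
Restrict the polynomial model to a line, parametrised by arclength $s$. Let $\phi(s)$ be $f^0$, or $\mu^0_y$, or the difference of two consecutive eigenvalues of one of the two matrices.
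\begin{enumerate}
\item[(a)] The function $\phi$ is real-analytic. There are at most $CN^4$ \emph{break points} which cut the line into intervals on each of which $\phi,\phi',\dots,\phi^{(r)}$ are monotone.
\item[(b)] If $[s-\rho,s+\rho]$ contains no break points and $|\phi|\le\varepsilon$ on it, then $|\phi^{(i)}|\le C\varepsilon\rho^{-i}$ on $[s-\rho/2,s+\rho/2]$ for $i\le r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Analyticity follows from the simplicity of the spectrum. We claim that $P(s,\phi(s))=0$ for a polynomial $P(s,t)\not\equiv0$ of degree at most $D=(k+1)N^2$. A difference of eigenvalues of two matrices $K,\tilde K$ is an eigenvalue of $K\otimes1-1\otimes\tilde K$, and we take the characteristic polynomial of this matrix. Next, $\psi(y)^2=\chi_y(\lambda)/\chi'(\lambda)$, where $\chi$ and $\chi_y$ are the characteristic polynomials of $K$ and of $K$ with the site $y$ deleted. So $\psi(y)^2$ is a root of $\det(t\chi'(K)-\chi_y(K))$. This polynomial is not zero, since $\chi'(K)$ is invertible.

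As $\phi$ is analytic, we may take $P$ irreducible. Then $P$ and $\partial_tP$ are coprime, so $\partial_tP(s,\phi(s))\not\equiv0$. Implicit differentiation gives
\[\phi^{(i)}(s)\,\big(\partial_tP(s,\phi(s))\big)^{2i-1}=P_i(s,\phi(s))~,\qquad\deg P_i\le2iD~.\]
If $P$ divides $P_i$, then $\phi^{(i)}\equiv0$. Otherwise $\phi^{(i)}$ has at most $2iD^2$ zeros, by B\'ezout's theorem. Taking these zeros for $1\le i\le r+1$ as break points proves (a).

If $\phi^{(i)}$ is monotone on $[s'-t,s'+t]$, then on one half of this interval it has constant sign and modulus at least $|\phi^{(i)}(s')|$. Hence $t|\phi^{(i)}(s')|\le2\sup|\phi^{(i-1)}|$, where the supremum is over this interval. Iterating with $t=\rho/(2r)$ proves (b).
\end{proof}

\begin{lemma}\label{l:av}
Let $\phi$ be a bounded measurable function on a cube $Q$, with variation at most $D$ on every segment parallel to a coordinate axis. Divide $Q$ into equal cubes whose side is $M$ times smaller, and let $\bar\phi$ be equal on each of them to the average of $\phi$. Then $\EE_Q|\phi-\bar\phi|\le2\nu D/M$.
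\end{lemma}

\begin{proof}
The map $\phi\mapsto\bar\phi$ is a product of at most $2\nu$ one-dimensional averaging operators $\mathsf A_i$. Each is a contraction in $L_1(\PP_Q)$, and $\EE_Q|\phi-\mathsf A_i\phi|\le D/M$. Now use the identity $\phi-\bar\phi=\sum_i\mathsf A_1\cdots\mathsf A_{i-1}(\phi-\mathsf A_i\phi)$.
\end{proof}

\subsection{Resonances between isolated eigenvalues}

For $j\ge n$ write $R=2^j\ge N$. The ratios $\ell_j/\ell_{j-1}$ and $\ell_{j+1}/\ell_j$ are at most $2^{-2j^2}$, and thus smaller than any fixed negative power of $R$. Define
\[X_j=\big\{\Gamma\ge\tfrac14\ell_{j-1}^\kappa~,\ \ |f|\le R^{\kappa+2}\ell_{j+1}^\kappa\big\}\setminus\mathcal E_j~.\]

\begin{lemma}\label{l:one}
For $j\ge n$ and every cube $Q$ of side $\ell_{j-1}$,
\[\PP_Q(X_j)\le1-\frac1{2(r+1)n^2}~.\]
\end{lemma}

\begin{proof}
Let $\ell=\ell_j$, let $h\le\ell$ be the step from Definition~\ref{d:irr}, and put $M=2B+8r$. It suffices to prove the bound for cubes $Q$ of the smaller side $\Lambda=R^M\ell$. We use the polynomial model on $Q$, and put $\varepsilon=C(R\Lambda)^\kappa$, with $C$ from (\ref{eq:taylor}). Let
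\[Y=\{z:\ z+ihe_1\in X_j\cap Q\ \text{ for } i=0,\dots,r\}~.\]
Clearly,
\begin{equation}\label{eq:Y}
1-\PP_Q(Y)\le(r+1)\big(1-\PP_Q(X_j)\big)+rR^{-M}~.
\end{equation}
We show that (\ref{eq:irr}) prevents $Y$ from filling $Q$.

\smallskip\noindent\emph{Step 1: linearisation.}
On $X_j\cap Q$ we have $\Gamma^0\ge\frac18\ell_{j-1}^\kappa$. By (\ref{eq:pert}), the function $F=f^0+\sum_y\mu^0_yu_y$ satisfies there
\[|F|\le R^{\kappa+2}\ell_{j+1}^\kappa+C\varepsilon^2\ell_{j-1}^{-\kappa}\le2^{-\kappa j^2}\ell^\kappa~.\]
Consequently,
\begin{equation}\label{eq:onY}
|\Delta_h^rF|\le2^r2^{-\kappa j^2}\ell^\kappa\quad\text{and}\quad|f^0|<3\varepsilon\qquad\text{on }Y~.
\end{equation}

\smallskip\noindent\emph{Step 2: the algebraic terms are small.}
On each line parallel to $e_1$, mark the break points of $f^0$ and of all the $\mu^0_y$. If $f^0$ is not constant on the line, mark also the points where $|f^0|=3\varepsilon$. By Lemma~\ref{l:alg}(a), at most $CR^5$ points are marked. Let $Y_1$ be the set of $z\in Q$ which lie within $\rho=R^{-7}\Lambda$ of a marked point of their line. Then $\PP_Q(Y_1)\le CR^{-2}$.

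Let $z\in Y\setminus Y_1$. On the segment of radius $\rho$ about $z$ we have $|f^0|<3\varepsilon$ and $|\mu_y^0|\le1$. Since $rh\le\rho/2$, Lemma~\ref{l:alg}(b) gives
\[|\Delta_h^rf^0(z)|\le C\varepsilon(h/\rho)^r~,\qquad|\Delta_h^i\mu^0_y(z)|\le C(h/\rho)^i\quad(i\le r)~.\]
We apply the discrete Leibniz rule,
\[\Delta_h^r(\mu^0_yu_y)(z)=\sum_{i=0}^r\binom ri\,\Delta_h^i\mu^0_y(z)\,\Delta_h^{r-i}u_y(z+ihe_1)~.\]
The term with $i=0$ equals $\mu^0_y(z)\Delta_h^rV_y(z)$, because $\Delta_h^rp_y=0$. By (\ref{eq:taylor}) and $r>\kappa+1$, each of the other terms is at most $CR^{7r}\varepsilon(h/\Lambda)^{\kappa+1}$ in modulus, and so is $\Delta_h^rf^0(z)$. Also, $\varepsilon(h/\Lambda)^{\kappa+1}\le CR^{\kappa-M}\ell^\kappa$. Summing over $y$ and using (\ref{eq:onY}), we obtain
\begin{equation}\label{eq:small}
\big|D_h[v,\mu^0(z)](z)\big|\le CR^{8r-M}\ell^\kappa=CR^{-2B}\ell^\kappa~,\qquad z\in Y\setminus Y_1~.
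\end{equation}

\smallskip\noindent\emph{Step 3: freezing the weights.}
Divide $Q$ into cubes of side $R^B\ell$, and let $\bar\mu$ be equal on each of them to the average of $\mu^0$. The sign of $\mu^0_y$ is determined by $y$, so $\|\bar\mu\|_1=2$. By Lemma~\ref{l:alg}(a), $\mu^0_y$ has variation at most $CR^4$ on every line. Lemma~\ref{l:av} gives $\EE_Q\|\mu^0-\bar\mu\|_1\le CR^{5+B-M}$. Hence $\|\mu^0-\bar\mu\|_1\le R^{6+B-M}$ outside a set $Y_2$ with $\PP_Q(Y_2)\le C/R$. Since $|\Delta_h^rv|\le C\ell^\kappa$, (\ref{eq:small}) implies
\[|D_h[v,\bar\mu]|\le CR^{-B-1}\ell^\kappa<R^{-B}\ell^\kappa\|\bar\mu\|_1\qquad\text{on }Y\setminus(Y_1\cup Y_2)~.\]
The vector $\bar\mu$ is constant on each of the small cubes, and $Y$ does not meet $\mathcal E_j$. By (\ref{eq:irr}), the set $Y\setminus(Y_1\cup Y_2)$ occupies a fraction at most $1-n^{-2}$ of each small cube. Thus $\PP_Q(Y)\le1-n^{-2}+C/R$. As $R\ge2^n$, the lemma follows from (\ref{eq:Y}).
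\end{proof}

\begin{lemma}\label{l:many}
Let $T=n^5$. For every integer $i\ge2n^2$,
\[\PP\big\{\Gamma\ge\tfrac12\ell_i^\kappa~,\ \ |f|\le\ell_{i+3T}^\kappa\big\}\le3\cdot2^{-2n^2}~.\]
\end{lemma}

\begin{proof}
Denote the event by $X$. Let $j$ run over the $T$ values $i+1,i+4,\dots,i+3T-2$, and write $R=2^j$ as before. Using the polynomial model separately on each cube of side $\ell_{j+1}$, define
\[S_j=\big\{\Gamma^0\ge\tfrac13\ell_{j-1}^\kappa~,\ \ |f^0|\le R^{\kappa+1}\ell_{j+1}^\kappa\big\}\setminus\mathcal E_j~.\]
On these cubes $|u_y|\le C(R\ell_{j+1})^\kappa$, and therefore $X\setminus\mathcal E_j\subset S_j\subset X_j$.

Let $\mathcal F_j$ be the $\sigma$-algebra generated by the cubes of side $\ell_j$, and put $s_j=\PP(S_j\mid\mathcal F_{j+2})$. By Lemma~\ref{l:alg}(a), inside a cube of side $\ell_{j+1}$ the indicator of $S_j$ has variation at most $CR^4$ on every segment. Lemma~\ref{l:av} gives
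\[\EE|\mathbf 1_{S_j}-s_j|\le CR^4\ell_{j+2}/\ell_{j+1}\le2^{-j}~.\]
By Lemma~\ref{l:one}, $\EE(s_j\mid\mathcal F_{j-1})\le1-cn^{-2}$. The functions $s_{j-3},s_{j-6},\dots$ are $\mathcal F_{j-1}$-measurable, so successive conditioning yields $\EE\prod_js_j\le(1-cn^{-2})^T\le e^{-cn^3}$. Finally,
\[\PP(X)\le\sum_j\PP(\mathcal E_j)+\sum_j\EE|\mathbf 1_{S_j}-s_j|+\EE\prod_js_j\le2\cdot2^{-i}+e^{-cn^3}~.\qedhere\]
\end{proof}

\subsection{Bisection, and Proof of Proposition~\ref{p:sep}}\label{s:bis}

Define the \emph{rank} of an interval as the number of binary digits of its cardinality; the empty interval has rank $0$. Deleting a middle point of a non-empty interval leaves two intervals of smaller rank. For $0\le m\le2n+2$ put
\[i_m=2n^2+3Tm~,\qquad\eta_m=\ell_{i_m}^\kappa~.\]
The sequence $\eta_m$ is decreasing. Since $i_m\le7n^6$, we have $\eta_m\ge2^{-n^{19}}$. Call a pair of disjoint non-empty intervals $I,\tilde I\subset[1,N]$ \emph{close} if $\dist(\sigma(K_I),\sigma(K_{\tilde I}))\le\eta_m$, where $m$ is the sum of their ranks.

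Let $z\in\mathcal R_n$. Then a close pair exists. Choose one with the least $m$, and choose eigenvalues $\lambda$ of $K_I$ and $\tilde\lambda$ of $K_{\tilde I}$ with $|\lambda-\tilde\lambda|\le\eta_m$. Delete a middle point of $I$, leaving $I_-$ and $I_+$. By minimality, every eigenvalue of $K_{I_-}\oplus K_{I_+}$ is at distance greater than $\eta_{m-1}$ from $\tilde\lambda$, and hence at distance at least $\frac12\eta_{m-1}$ from $\lambda$. By Cauchy's interlacing theorem, one of these eigenvalues lies between $\lambda$ and any other eigenvalue of $K_I$. So the rest of $\sigma(K_I)$ is at distance at least $\frac12\eta_{m-1}$ from $\lambda$. The same argument applies to $\tilde\lambda$. Thus
\[\Gamma\ge\tfrac12\eta_{m-1}~,\qquad|f|\le\eta_m~.\]
This is the event of Lemma~\ref{l:many} with $i=i_{m-1}$. There are at most $N^6$ choices of $I,\tilde I,a,\tilde a$, and they determine $m$. Therefore $\PP(\mathcal R_n\cap\Omega)\le3N^62^{-2n^2}\le2^{-n^2}$.\qed

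\section{Irregular hulls: Proof of Proposition~\ref{p:ex}}\label{S:ex}

In this section $j$ is large, $R=2^j$ and $\ell=\ell_j$. We use the following elementary fact. If the derivatives of $w_j$ of order $i$ are $O(\ell_j^{\kappa-i})$ for $0\le i\le k+1$, then $\sum_jw_j\in C^\kappa$, with a corresponding bound on the norm. Indeed, $\sum_j\ell_j^{\kappa-k}\min(1,t/\ell_j)\le Ct^{\kappa-k}$, because $0<\kappa-k<1$. In particular, the function (\ref{eq:w}) belongs to $C^\kappa$.

\subsection{An open dense set}

Here $\Omega=\TT^\nu\times\TT^\nu$, the step is $h=\ell$, and $Q$ denotes a cube of side $R^3\ell$. Averaging over the frequency makes the translates of any hull nearly orthogonal.

\begin{lemma}\label{l:L2}
For every $u\in C^\kappa(\TT^\nu)$, every $\mu\in\RR^R$ and every $Q$,
\[\EE_Q|D_\ell[u,\mu]|^2\le C\,\|u\|_\kappa^2\,\ell^{2\kappa}\,\|\mu\|_2^2~.\]
\end{lemma}

\begin{proof}
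Assume that $\|u\|_\kappa=1$, and let $q=\Delta_\ell^ru$. Then $|q|\le C\ell^\kappa$. Since $r-1>\kappa$, telescoping gives
\begin{equation}\label{eq:tele}
\Big|\sum_{m=0}^{R-1}q(\cdot+m\ell e_1)\Big|\le2\sup|\Delta_\ell^{r-1}u|\le C\ell^\kappa~.
\end{equation}
Let $y\ne y'$ and $0\le m<R$. Translate $(\omega_1,\alpha_1)$ by $\frac{m\ell}{y-y'}(-y',1)$. This fixes $\omega+\alpha y'$ and moves $\omega+\alpha y$ by $m\ell e_1$. Each coordinate is shifted by at most $R^2\ell$, which is a fraction $1/R$ of the side of $Q$. So the translation changes $\EE_Q\,q(\omega+\alpha y)q(\omega+\alpha y')$ by at most $C\ell^{2\kappa}/R$. Averaging over $m$ and using (\ref{eq:tele}), we see that this expectation is itself $O(\ell^{2\kappa}/R)$. It remains to expand the square and use $\|\mu\|_1^2\le R\|\mu\|_2^2$.
\end{proof}

Define
\[\chi(v)=\liminf_{j\to\infty}\ \min_Q\ \min_{\mu\in\RR^R,\ \|\mu\|_2=1}\ \ell^{-\kappa}\,\EE_Q|D_\ell[v,\mu]|~,\qquad\mathcal U=\{v\in C^\kappa(\TT^\nu):\chi(v)>0\}~.\]
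By Lemma~\ref{l:L2}, $|\chi(v)-\chi(\tilde v)|\le C\|v-\tilde v\|_\kappa$. Hence $\mathcal U$ is open. If $v\in\mathcal U$, then Lemma~\ref{l:L2} and the Paley--Zygmund inequality give, for large $j$ and all $Q$ and $\mu$,
\[\PP_Q\big\{|D_\ell[v,\mu]|\ge\tfrac14\chi(v)\,\ell^\kappa\|\mu\|_2\big\}\ge c\,\chi(v)^2/\|v\|_\kappa^2~.\]
As $\|\mu\|_2\ge R^{-1/2}\|\mu\|_1$, the hull $v$ is irregular, with $B=3$ and $\mathcal E_j=\varnothing$.

It remains to show that $\mathcal U$ is dense. Fix a smooth $1$-periodic function $\varphi\not\equiv0$ with $0\le\varphi\le1$ which vanishes near the integers. Let $\xi_{j,m}$, where $j\ge1$ and $m$ is a residue modulo $1/\ell_j$, be independent symmetric random signs; expectation over them is denoted $\mathbf E$. The function
\[w_\xi(\omega)=\sum_{j\ge1}\ell_j^\kappa\,\xi_{j,\lfloor\omega_1/\ell_j\rfloor}\,\varphi(\omega_1/\ell_j)\]
satisfies $\|w_\xi\|_\kappa\le C$ for every choice of the signs. Density therefore follows from the next lemma, with $\tau\to0$.

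\begin{lemma}\label{l:dense}
For every $v_0\in C^\kappa(\TT^\nu)$ and $\tau>0$, almost surely $\chi(v_0+\tau w_\xi)\ge c_0\tau$, where $c_0=\frac1{16}\int_0^1\varphi^2$.
\end{lemma}

\begin{proof}
Fix $j$, $Q$ and $\mu$ with $\|\mu\|_2=1$. Condition on the signs of all the levels other than $j$, and consider
\[\Phi=\ell^{-\kappa}\,\EE_Q|D_\ell[v_0+\tau w_\xi,\mu]|\]
as a function of the signs $\xi_m=\xi_{j,m}$. Put $t_y=(\omega_1+\alpha_1y)/\ell$. At a point of $Q$, the quantity $\ell^{-\kappa}D_\ell$ is the sum of a term independent of these signs and of
\begin{equation}\label{eq:rad}
\tau\sum_y\mu_y\,\varphi(t_y)\sum_{i=0}^r(-1)^{r-i}\binom ri\,\xi_{\lfloor t_y\rfloor+i}~.
\end{equation}
Suppose that $\dist(\alpha_1y,\ZZ)\ge(r+2)\ell$ for $1\le y<R$. This condition involves only $\alpha$, and it fails on a fraction at most $CR^{-2}$ of $Q$. Under it, all the indices in (\ref{eq:rad}) are distinct. By Jensen's and Khintchine's inequalities,
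\[\ell^{-\kappa}\,\mathbf E|D_\ell|\ge\frac\tau2\Big(\sum_y\mu_y^2\varphi(t_y)^2\Big)^{1/2}\ge\frac\tau2\sum_y\mu_y^2\varphi(t_y)^2~.\]
Averaging first over $\omega_1$ and then over the other variables, we get $\mathbf E\Phi\ge4c_0\tau$.

Reversing the sign $\xi_m$ changes $\Phi$ by at most
\[d_m=C\tau\sum_y|\mu_y|\;\PP_Q\big\{m\in\lfloor t_y\rfloor+\{0,\dots,r\}\big\}~.\]
We have $\max_md_m\le C\tau R^{1/2-3}$ and $\sum_md_m\le C\tau R^{1/2}$, so $\sum_md_m^2\le C\tau^2R^{-2}$. By the bounded differences inequality \cite{McD}, the probability that $\Phi\le2c_0\tau$ is at most $\exp(-cR^2)$.

By Lemma~\ref{l:L2}, $\Phi$ is a Lipschitz function of $\mu$ in the Euclidean norm, with a constant independent of $j$, $Q$ and $\xi$. So there is a net of at most $C_1^R$ unit vectors, $C_1=C_1(v_0,\tau)$, such that the bound $\Phi>2c_0\tau$ on the net implies $\Phi\ge c_0\tau$ on the unit sphere. There are at most $2^{2\nu j^3}$ cubes, and
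\[\sum_j2^{2\nu j^3}\,C_1^{2^j}\exp(-c4^j)<\infty~.\]
The Borel--Cantelli lemma completes the proof.
\end{proof}

This proves part (a) of Proposition~\ref{p:ex}.

\subsection{The explicit hulls}

Now $\alpha$ is fixed and satisfies (\ref{eq:dioph}), $\Omega=\TT^\nu\times\{\alpha\}$, and $v=v_0+\tau w$. Constants may depend on $v_0$, $\tau$ and $\alpha$. We verify Definition~\ref{d:irr} with
\[h=R^{-3}\ell~,\qquad B=A+3r+10~.\]
Let $Q$ be a cube of side $R^B\ell$, let $n\le j$ be large, and let $\mu\in\RR^{2^n}$ satisfy $\|\mu\|_1=1$. Put
\[\theta(t)=\ell^{-1}\big(t+R^{-5}\cos2\pi t\big)~,\qquad x_y(t)=\theta(t+\alpha_1y)~,\qquad U(t)=\sum_y\mu_y\saw(x_y(t))~.\]

\smallskip\noindent\emph{Step 1: reduction to $U$.}
We may assume that $\kappa'<k+1$. The contribution of $v_0$ to $\Delta_h^rv$ is $O(h^{\kappa'})$. The $i$-th term of (\ref{eq:w}) contributes $O(\ell_i^{\kappa-r}h^r)$ if $i<j$, and $O(\ell_i^\kappa)$ if $i>j$. The sum of all these contributions is $O(2^{-cj^2}\ell^\kappa)$.

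For the $j$-th term, note that $\theta'=\ell^{-1}(1+O(R^{-5}))$ and that the higher derivatives of $\theta$ are $O(\ell^{-1})$. If $\dist(\theta(t),\ZZ)\ge2rR^{-3}$, then on $[t,t+rh]$
\[(b\circ\theta)^{(r)}=\ell^{-r}\big(\saw(\theta(t))+O(R^{-3})\big)~.\]
The condition on the distance holds at all the points $t=\omega_1+\alpha_1y$, except on a fraction at most $CR^{-2}$ of $Q$. Outside this part of $Q$,
\begin{equation}\label{eq:red}
D_h[v,\mu]=\tau R^{-3r}\ell^\kappa\big(U(\omega_1)+O(R^{-3})\big)~.
\end{equation}

\smallskip\noindent\emph{Step 2: the differences $x_y-x_{y'}$ equidistribute.}
For $y\ne y'$,
\begin{equation}\label{eq:drift}
(x_y-x_{y'})'(t)=-4\pi R^{-5}\ell^{-1}\,\sin\big(\pi(y-y')\alpha_1\big)\,\cos\big(2\pi t+\pi(y+y')\alpha_1\big)~.
\end{equation}
Let $\mathcal E_j$ be the union of the cubes of side $R^B\ell$ which contain a point where $|\cos(2\pi\omega_1+\pi m\alpha_1)|\le R^{-3}$ for some $1\le m\le2R$. Then $\PP(\mathcal E_j)\le CR^{-2}\le2^{-j}$. Assume from now on that $Q\not\subset\mathcal E_j$. On $Q$, the derivative (\ref{eq:drift}) has constant sign and varies by a factor of at most $2$. By (\ref{eq:dioph}), its modulus is at least $cR^{-A-8}\ell^{-1}$. So $x_y-x_{y'}$ runs over an interval of length at least $1$, and
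\begin{equation}\label{eq:unif}
\PP_Q\{\dist(x_y-x_{y'},\ZZ)\le\rho\}\le8\rho~,\qquad\rho>0~.
\end{equation}

\smallskip\noindent\emph{Step 3: the jumps of $U$ do not cancel.}
Since $\sum_{m\le2^n}1/m\le2n$, there is an $m$ such that the $m$-th largest of the numbers $|\mu_y|$, which we denote $a$, satisfies $ma\ge1/(2n)$. In particular, $a\ge R^{-2}$. Call the $m$ sites with the largest $|\mu_y|$ \emph{heavy}, and put $\rho=a/1000$.

A \emph{knot} of $y$ is a point $t$ with $x_y(t)\in\ZZ$. Consecutive knots of $y$ are at distance $\ell(1+O(R^{-5}))$. A knot $t_0$ of a heavy site $y$ is \emph{isolated} if the sum of $|\mu_{y'}|$ over the sites $y'\ne y$ which have a knot within $2\rho\ell$ of $t_0$ is at most $a/4$.

Suppose that $y'$ has a knot within $2\rho\ell$ of $t_0$. Then $\dist(x_y-x_{y'},\ZZ)\le3\rho$ at $t_0$. By (\ref{eq:drift}), this distance stays below $4\rho$ until the next knot of $y$. So if $t_0$ is not isolated, the function
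\[W_y=\sum_{y'\ne y}|\mu_{y'}|\;\mathbf 1\{\dist(x_y-x_{y'},\ZZ)\le4\rho\}\]
exceeds $a/4$ between $t_0$ and the next knot of $y$. By (\ref{eq:unif}) and Markov's inequality, $\PP_Q\{W_y>a/4\}\le128\rho/a<1/7$. Hence each heavy site has at least $R^B/2$ isolated knots in the $\omega_1$-side of $Q$, at distance at least $\ell$ from its endpoints.

Let $t_0$ be an isolated knot of a heavy site $y$. The term of $U$ with index $y$ jumps at $t_0$ by at least $a$ in modulus. Apart from this jump, the variation of $U$ on $(t_0-\rho\ell,t_0+\rho\ell)$ is at most $a/4+4\rho\le a/2$. So any value of $U$ on the left half of this interval differs by at least $a/2$ from any value on the right half. It follows that $|U|\ge a/4$ on the whole of one of the halves. By the definition of isolation, these intervals are disjoint for different pairs $(y,t_0)$. Therefore
\[\PP_Q\{|U|\ge a/4\}\ge\frac{m\rho}2\ge\frac1{4000\,n}~.\]
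Combining this with (\ref{eq:red}) and $a\ge R^{-2}$, we find that
\[|D_h[v,\mu]|\ge\tfrac18|\tau|R^{-3r-2}\ell^\kappa\ge R^{-B}\ell^\kappa\]
on a fraction of $Q$ which is at least $1/(4000n)-CR^{-2}\ge n^{-2}$. This is (\ref{eq:irr}), and part (b) of Proposition~\ref{p:ex} is proved.\qed

\end{document}
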